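# The sharp isoperimetric inequality for the first Steklov eigenvalue in dimensions $n\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we determine the supremum of the first nonzero Steklov eigenvalue among all domains in $\mathbb R^n$ of given volume and given perimeter. This solves the higher-dimensional Weinstock problem, in which only the perimeter is fixed. That supremum is not attained: maximising sequences converge to a ball with a solid shell and a finely perforated core, whose density we identify. We also find the optimal growth rate in $k$ of the $k$-th perimeter-normalised eigenvalue. It exceeds the Weyl rate.

## 1. Introduction

Throughout, $n\ge3$, $m=n-1$, $\mathbb B$ is the unit ball of $\mathbb R^n$, and $\omega=|\partial\mathbb B|$. A *domain* is a bounded connected open set with Lipschitz boundary. Its Steklov eigenvalues $0=\sigma_0<\sigma_1\le\cdots$ are the min–max values of $\int_\Omega|\nabla\varphi|^2/\int_{\partial\Omega}\varphi^2$.

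Girouard and Polterovich [GP, Open Problem 2] ask:

> What is the maximal value of $\sigma_1(\Omega)$ among Euclidean domains $\Omega\subset\mathbb R^n$ of fixed perimeter? On which domain (or in the limit of which sequence of domains) is it realized?

### Previous results

In the plane, the disc is optimal among simply connected domains (Weinstock [Ws]). Among all planar domains, $\sup\sigma_1|\partial\Omega|=8\pi$ (Kokarev [Ko], Girouard–Karpukhin–Lagacé [GKL]). For $n\ge3$ the following was known.

* The ball is optimal for fixed volume (Brock [Br]).
* For fixed perimeter, the ball is optimal among convex domains [BFNT] and among outward-minimising domains [GWZ], but not among contractible ones (Fraser–Schoen [FS]).
* Colbois, El Soufi and Girouard [CEG] proved, for smooth domains,
$$\sigma_k(\Omega)\,|\partial\Omega|\,|\Omega|^{(2-n)/n}\le C_nk^{2/n}.\tag{1}$$
Hence $\sigma_k|\partial\Omega|^{1/(n-1)}\le C_n'k^{2/n}$. The sharp constant for $k=1$ was not known in any dimension $n\ge3$; see [FS, V].
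* The normalisation in (1) was singled out by Karpukhin and Métras [KM]. Vinokurov [V] found the sharp constants in (1) for $k=1,2$ when $n\ge7$, and left $3\le n\le6$ open. Longa [L] showed that the analogous functional for $\mathrm O(n-1)$-invariant eigenfunctions is unbounded.

### The optimal profile

A *profile* is a pair $u=(f,g)$ of functions of $r=|x|$. It defines a map into $\mathbb R^{n+1}$ and an energy density,
$$\mathbf u(x)=\big(f(r)\,x/r,\ g(r)\big),\qquad e_u=|\nabla\mathbf u|^2=f'^2+g'^2+mf^2/r^2 .$$
For $s\in(0,1)$ we define a profile $u_s=(f_s,g_s)$ on $(0,1]$ and a radius $\rho_s\in(0,1)$. Put
$$F(r)=(m+s)r+(1-s)r^{-m},\qquad \rho_+=\Big(\frac{m(1-s)}{m+s}\Big)^{1/n}.$$
The function $F$ is convex, with minimum at $\rho_+$.

**If $n\ge7$,** let $\rho_s=\rho_+$. Set $u_s=(1,0)$ on $(0,\rho_s]$ and $u_s=(F/F(\rho_s),0)$ on $[\rho_s,1]$. Put $\Phi_{\max}=\pi/2$.

**If $3\le n\le6$,** let $\Phi$ be the solution of
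$$\phi''+\frac mr\phi'=\frac m{r^2}\sin\phi\cos\phi\tag{2}$$
with $\Phi(0)=0$ and $\Phi'(0)=1$. It describes the rotationally symmetric harmonic map $\mathbb R^n\to\mathbb S^n$ of Jäger and Kaul [JK]. It increases up to a radius $\tau_2$, where it takes its maximum $\Phi_{\max}\in(\pi/2,\pi)$.

For $0<\tau<\tau_2$, let $U_\tau$ be the $C^1$ profile that equals $(\sin\Phi,\cos\Phi)$ for $r\le\tau$ and has the form $(ar+br^{-m},\,cr^{2-n}-d)$ for $r\ge\tau$. By Lemma 6 there is exactly one pair $(\tau,R)$ with $R>\tau$ and $R\,U_\tau'(R)=s\,U_\tau(R)$. Set $u_s(r)=U_\tau(Rr)$ and $\rho_s=\tau/R$.

In both cases $u_s'(1)=su_s(1)$. Define
$$V_s=e_{u_s}\mathbf 1_{\{r<\rho_s\}},\qquad M(s)=\int_0^1V_s\,r^m\,dr,\qquad P(s)=1+\frac{M(s)}s .$$
The measure $\mu_s=dS|_{\partial\mathbb B}+s^{-1}V_s\,dx$ has mass $\omega P(s)$. Explicitly,
$$M(s)=\frac{\rho_s^{\,n-2}}{n-2}\cdot\begin{cases}m,& n\ge7,\\ m\sin^2\Phi(\tau)-\tau^2\Phi'(\tau)^2,&3\le n\le6.\end{cases}\tag{3}$$

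### New results

**Theorem 1.** *The function $P:(0,1)\to(1,\infty)$ is a decreasing homeomorphism. For each $s\in(0,1)$ the following hold.*

*(a) If $|\Omega|=|\mathbb B|$ and $|\partial\Omega|=\omega P(s)$, then $\sigma_1(\Omega)<s$.*

*(b) There are smooth domains with $|\Omega_j|=|\mathbb B|$, $|\partial\Omega_j|=\omega P(s)$ and $\sigma_1(\Omega_j)\to s$.*

*(c) Suppose $|\Omega_j|\to|\mathbb B|$, $|\partial\Omega_j|\to\omega P(s)$ and $\sigma_1(\Omega_j)\to s$. Then, after translations, $|\Omega_j\triangle\mathbb B|\to0$ and $dS|_{\partial\Omega_j}$ converges weakly to $\mu_s$.*

This gives the best bound on $\sigma_1$ at every isoperimetric ratio, with Brock's inequality as the endpoint $s=1$. Optimising in $s$ answers both parts of the question above.

**Corollary 2.** *For every $n\ge3$,*
$$\sup_{\Omega\subset\mathbb R^n}\sigma_1(\Omega)^{n-1}|\partial\Omega|=\omega\max_{0<s<1}\big(s^{n-1}+s^{n-2}M(s)\big).$$
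*The supremum is not attained. After similarities, every maximising sequence has a subsequence that converges as in Theorem 1(c), for some maximising $s$.*

For $n\ge7$ the function to be maximised is
$$s^{n-1}+\frac{n-1}{n-2}\,s^{n-2}\Big(\frac{(n-1)(1-s)}{n-1+s}\Big)^{(n-2)/n}.$$
For $n=3$ a numerical evaluation, not used in the proofs, gives a maximum of about $1.41$, at $s\approx0.89$ and $\rho_s\approx0.43$. The ball has value $1$.

The endpoint $s=0$ gives the sharp constant in (1) for $k=1$, including the four dimensions left open in [V].

**Corollary 3.** *For every $n\ge3$,*
$$\sup_{\Omega\subset\mathbb R^n}\sigma_1(\Omega)\,|\partial\Omega|\,|\Omega|^{(2-n)/n}=\frac{n(n-1)}{n-2}\,|\mathbb B|^{2/n}\sin^2\Phi_{\max},$$
*and the supremum is not attained.*

It is also asked in [GP, §4] whether $\sigma_k|\partial\Omega|^{1/(n-1)}\le C_nk^{1/(n-1)}$, as Weyl's law suggests. Perforated balls show that this is false, and they realise the true rate.

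**Theorem 4.** *Over smooth domains in $\mathbb R^n$, and up to constants depending only on $n$,*
$$\sup_\Omega\ \sigma_k(\Omega)\,|\partial\Omega|^{1/(n-1)}\asymp k^{\frac{n^2-2}{n(n-1)^2}}\qquad(k\ge1).$$
*The exponent lies strictly between $1/(n-1)$ and $2/n$.*

**Method.** Our trial maps take values outside the open unit ball of $\mathbb R^{n+1}$ and solve an obstacle problem. The contact set becomes the perforated core. For $n\le6$ the last component must also be balanced, and we do this along an explicit mountain-pass path.

The centring and rearrangement steps go back to Weinberger [Wb]. The exponential extension and the use of the divergence theorem follow Freitas–Laugesen [FL]. Min–max families of sphere-valued maps were used for eigenvalue bounds by Karpukhin–Stern [KS]. The perforation argument is a variant of [GHL, GKL].

## 2. Core–shell profiles

Write $L_0y=y''+my'/r$ and $L_1y=L_0y-my/r^2$. A dot denotes $r\,d/dr$. For a profile $u$ put
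$$w=|u|^2-1,\qquad J(u)=\int_0^1e_u\,r^m\,dr-s\,w(1).$$
If $\phi$ solves (2), then $u=(\sin\phi,\cos\phi)$ satisfies $L_1f=-e_uf$ and $L_0g=-e_ug$.

A Lipschitz profile on $(0,1]$ is a *core–shell profile* with core radius $\rho\in(0,1)$ if:

* $f>0$, and $|u|=1$ on $(0,\rho]$;
* $u$ is $C^1$, except that $g'$ may jump at one point $z\le\rho$ with $g(z)=0$;
* away from $z$ and $\rho$, we have $L_1f=-Vf$ and $L_0g=-Vg$, where $V=e_u\mathbf 1_{(0,\rho)}$.

**Lemma 5.** *Core–shell profiles have the following properties.*

*(i) $f/r$ is nonincreasing.*

*(ii) $w>0$ and $w'>0$ on $(\rho,1]$.*

*(iii) Consider a family in which $\rho$, the point $z<\rho$ (if present) and the smooth pieces of $u$ depend smoothly on a parameter. If $\delta$ denotes the derivative in that parameter, then*
$$\delta\int_0^1e_u\,r^m\,dr=2u'(1)\cdot\delta u(1)+z^m\big(g'(z+)^2-g'(z-)^2\big)\,\delta z .$$

*Proof.* (i) The function $r^{n+1}(f/r)'$ tends to $0$ at $0$, and its derivative is $r^nL_1f\le0$.

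(ii) We have $w(\rho)=w'(\rho)=0$, and $L_0w=2e_u>0$ on $(\rho,1)$.

(iii) Differentiate on each piece and integrate by parts. The interior terms vanish because $Vu\cdot\delta u=0$. What remains is $r^m(e_u\,\delta r+2u'\cdot\delta u)$, evaluated between the endpoints of each piece. The two terms at $\rho$ cancel, since $u$ is $C^1$ there. At $z$ we have $u=(1,0)$, so $\delta u=-u'\,\delta z$ on each side. This gives the formula. ∎

**The function $\Phi$.** Let $3\le n\le6$. Equation (2) reads $\ddot\phi+(n-2)\dot\phi=m\sin\phi\cos\phi$, and $\Phi$ is a branch of the unstable manifold of the saddle $(0,0)$. The quantity $\dot\phi^2+m\cos^2\phi$ decreases along nonconstant solutions. Hence $0<\Phi<\pi$ and $(\Phi,\dot\Phi)\to(\pi/2,0)$.

This limit point is a focus, because $(n-2)^2<4m$. So $\Phi$ increases, crosses $\pi/2$ at a radius $\tau_1$, and has a first critical point $\tau_2>\tau_1$, which is its global maximum. Put $v_0=\dot\Phi(\tau_1)$.

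The function $\xi=\sin\Phi-\dot\Phi$ tends to $0$ as $r\to0$ and satisfies
$$\dot\xi+(n-2+\cos\Phi)\,\xi=(n-2)\sin\Phi\,(1-\cos\Phi)>0.$$
Therefore
$$\dot\Phi<\sin\Phi,\qquad\text{and in particular}\qquad 0<v_0<1.\tag{4}$$

**Lemma 6.** *Let $3\le n\le6$ and $0<s<1$. There is a unique pair $(\tau,R)$ with $0<\tau<\tau_2$, $R>\tau$ and $RU_\tau'(R)=sU_\tau(R)$. It depends smoothly on $s$, and $u_s$ is a core–shell profile.*

*As $s\to0$, both $\tau$ and $R$ tend to $\tau_2$. As $s\to1$, $\tau$ has a positive limit and $R\asymp(1-s)^{-1/n}$.*

*Proof.* Evaluate $f=\sin\Phi$, $g=\cos\Phi$ and their energy density $e$ at $\tau$. The $C^1$ matching gives
$$a=\frac{mf+\dot f}{n\tau},\quad b=\frac{\tau^m(f-\dot f)}n,\quad c=-\frac{\tau^{n-2}\dot g}{n-2},\quad d=-g-\frac{\dot g}{n-2}.$$
By (4), $a,b,c>0$ on $(0,\tau_2)$. Using $L_1f=-ef$ and $L_0g=-eg$, we compute
$$\frac{\mathrm d}{\mathrm d\tau}\frac ba=\frac{\tau^mef^2}{na^2}>0,\qquad \frac{\mathrm d}{\mathrm d\tau}\frac dc=\frac{\tau^meg^2}{(n-2)c^2}\ge0 .$$
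Thus $d/c$ increases strictly from $-\infty$ to $+\infty$ on $(0,\tau_2)$. Let $\tau_0$ be its zero.

Consider $(\tilde f,\tilde g)=(ar+br^{-m},cr^{2-n}-d)$ on all of $(0,\infty)$. This pair satisfies the required condition at $R$ if and only if
$$\frac ba=R^n\,\frac{1-s}{m+s},\qquad \frac dc=R^{2-n}\,\frac{n-2+s}s.\tag{5}$$
These equations force $\tau>\tau_0$. Eliminating $R$ gives
$$\Big(\frac ba\Big)^{n-2}\Big(\frac dc\Big)^n=\Big(\frac{1-s}{m+s}\Big)^{n-2}\Big(\frac{n-2+s}s\Big)^n .$$
On $(\tau_0,\tau_2)$ the left side increases from $0$ to $\infty$ with positive derivative. So (5) has a unique solution, and it is smooth in $s$. The stated limits follow from (5), since $b/a\to\tau_2^n/m$ as $\tau\to\tau_2$.

It remains to show that $R>\tau$. The Wronskian $W=r^m(\tilde g\tilde f'-\tilde f\tilde g')$ vanishes at $R$ and satisfies $W'=mr^{m-2}\tilde f\tilde g$. The function $\tilde g$ is decreasing, and $\tilde g(R)=R\tilde g'(R)/s<0$. Hence $W\le0$ on $[R,\infty)$. But $W(\tau)=\tau^m\Phi'(\tau)>0$, so $\tau<R$. ∎

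**Lemma 7.** *For all $n\ge3$, formula (3) holds and $J(u_s)=s+M(s)=sP(s)$. This function of $s$ is strictly decreasing. Moreover,*
$$M(0+)=\frac m{n-2}\sin^2\Phi_{\max},\qquad M(s)\asymp(1-s)^{(n-2)/n}\quad\text{as }s\to1.$$
*In particular, $P$ is a decreasing homeomorphism onto $(1,\infty)$.*

*Proof.* For a solution of (2), the derivative of $r^{n-2}(m\sin^2\phi-\dot\phi^2)$ is $(n-2)e_ur^m$. This gives (3), and the two limits follow from Lemma 6 or from the formula for $\rho_+$.

Integration by parts gives $\int_0^1e_{u_s}r^m\,dr=M(s)+s|u_s(1)|^2$, so $J(u_s)=s+M(s)$. By Lemma 5(iii) and $u_s'(1)=su_s(1)$, the derivative of this quantity in $s$ is $1-|u_s(1)|^2<0$. ∎

## 3. A calibration

Fix $s\in(0,1)$. From now on every profile on $(0,1]$ is extended by
$$u(r)=\exp(s(r-1))\,u(1)\qquad(r>1).$$
Define
$$h_u=e_u-s\operatorname{div}(w\,x/r)=e_u-s(w'+mw/r),$$
$$\kappa_u=mf(1)^2-s^2|u(1)|^2-sm\,w(1),$$
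$$\chi(r)=(m-sm-s^2)-\exp(2s(r-1))\Big(\frac m{r^2}-\frac{sm}r-s^2\Big).$$
Then $\chi(1)=0$. With $y=sr$ we have
$$\chi'(r)=r^{-3}\exp(2s(r-1))\,\big(2y^3+m(2y^2-3y+2)\big)>0.$$

Call a Lipschitz profile on $(0,1]$ *calibrated* if $f>0$, $|u|\ge1$ and, almost everywhere,
$$h_u\ge\kappa_u\ \text{ on }(0,1),\qquad h_u\le\kappa_u-f(1)^2\chi\ \text{ on }(1,\infty).$$

Let $Q_\Omega(\varphi)=\int_\Omega|\nabla\varphi|^2-s\int_{\partial\Omega}|\varphi|^2$. The map $\mathbf u$ lies in $H^1_{\rm loc}(\mathbb R^n)$ even if $f(0+)\ne0$, because $n\ge3$.

**Lemma 8.** *If $u$ is calibrated and $\Omega$ is any domain, then*
$$s|\partial\Omega|+Q_\Omega(\mathbf u)+f(1)^2\int_{\Omega\setminus\mathbb B}\chi\ \le\ \omega J(u)+\kappa_u\big(|\Omega|-|\mathbb B|\big).\tag{6}$$

*Proof.* Since $w\ge0$, the divergence theorem gives
$$s|\partial\Omega|+Q_\Omega(\mathbf u)=\int_\Omega e_u-s\int_{\partial\Omega}w\le\int_\Omega h_u.$$
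By the definition of a calibrated profile,
$$\int_\Omega(h_u-\kappa_u)\le\int_{\mathbb B}(h_u-\kappa_u)-f(1)^2\int_{\Omega\setminus\mathbb B}\chi.$$
Finally, $\int_{\mathbb B}h_u=\omega J(u)$. ∎

**Lemma 9.** *Let $u$ be a Lipschitz profile with $f>0$, $|u|\ge1$ and $|g|\le1$ on $(0,1]$. Suppose that $f/r$ is nonincreasing on $(0,1]$ and that $f'(1)=sf(1)$. Suppose also that, for some $\rho\in(0,1)$:*

* *$|u|=1$ on $(0,\rho]$;*
* *$L_1f=0$ on $(\rho,1)$;*
* *$L_0g=0$ on $(\rho,1)$, except possibly at one zero $z$ of $g$.*

*Then $u$ is calibrated.*

*Proof.* On $(0,\rho)$ we have $h_u=e_u\ge mf^2/r^2\ge mf(1)^2\ge\kappa_u$.

For $r>\rho$ write $h_u=h_1+h_0$, where
$$h_1=(f'-sf)^2+\Big(\frac m{r^2}-\frac{sm}r-s^2\Big)f^2,\qquad h_0=(g'-sg)^2-s^2g^2+\frac{sm}r(1-g^2).$$
Then $\kappa_u=\kappa_1+\kappa_0$, where $\kappa_i=h_i(1+)$.

On $(1,\infty)$ we have $h_1=\kappa_1-f(1)^2\chi$. There also $h_0\le\kappa_0$, because $g'=sg$, $g^2\ge g(1)^2$ and $g(1)^2\le1$.

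On $(\rho,1)$, away from $z$, the equations give
$$h_1'=-\frac{2m}r\Big(f'-\frac fr\Big)^2-s\Big(2f'^2+\frac{mf^2}{r^2}\Big)\le0,$$
$$h_0'=-\frac{2m}rg'^2-s\Big(2g'^2+\frac{m(1-g^2)}{r^2}\Big)\le0 .$$
At the right endpoints, $h_i(1-)\ge\kappa_i$ and $h_0(z-)\ge sm/z\ge\kappa_0$. Hence $h_i\ge\kappa_i$ on $(\rho,1)$. ∎

## 4. Balanced trial maps

**Lemma 10.** *Let $u^t=(f^t,g^t)$, $t\in[0,1]$, be profiles with $f^t>0$ that are jointly continuous in $(r,t)$ and uniformly bounded for bounded $r$. Suppose that for every $x_0\in\mathbb R^n$,*
$$\int_{\partial\Omega}g^0(|x-x_0|)\,dS\ \ge\ 0\ \ge\ \int_{\partial\Omega}g^1(|x-x_0|)\,dS.$$
*Then $\int_{\partial\Omega}\mathbf u^t(x-x_0)\,dS=0$ for some $x_0$ and $t$.*

*Proof.* Denote the last integral by $X(x_0,t)=(X',X'')\in\mathbb R^n\times\mathbb R$. It is continuous by dominated convergence. Take a ball $B_L\supset\overline\Omega$ centred at $0$, and let $\Pi$ be the nearest-point projection onto $C=\overline{B_L}\times[0,1]$.

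By Brouwer's theorem, $y\mapsto\Pi(y+X(y))$ has a fixed point. At that point $X$ lies in the outer normal cone of $C$. But $X'\cdot x_0<0$ when $|x_0|=L$, while $X''\ge0$ at $t=0$ and $X''\le0$ at $t=1$. Hence $X=0$ there. ∎

The following proposition is the main step.

**Proposition 11.** *Let $|\Omega|$ be sufficiently close to $|\mathbb B|$, depending only on $n$ and $s$. After translating $\Omega$, there is a calibrated profile $u$ with*
$$\int_{\partial\Omega}\mathbf u=0,\qquad J(u)\le J(u_s).$$
*Along a sequence with $|\Omega_j|\to|\mathbb B|$ and bounded perimeter, such profiles $u_j$ can be chosen so that:*

* *$\kappa_{u_j}$ is bounded;*
* *if $J(u_j)\to J(u_s)$, then $f_j\to f_s$ in $W^{1,\infty}_{\rm loc}(0,\infty)$.*

If $n\ge7$, then $g_s=0$ and $u_s$ is calibrated by Lemmas 5 and 9. Lemma 10, applied to the constant family, proves the proposition.

Now let $3\le n\le6$, and let $\tau$ be as in Lemma 6. On $(0,1]$ put
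$$G(r)=1+\frac{s(1-r^{2-n})}{n-2},\qquad z_0=\Big(\frac s{n-2+s}\Big)^{1/(n-2)}.$$
Then $L_0G=0$, $G(1)=1$, $G'(1)=s$ and $G(z_0)=0$. On $[\rho_s,1]$, the function $f_s$ is a positive multiple of $F$ and $g_s$ is a negative multiple of $G$. The argument depends on whether $g_s$ vanishes in the shell or in the core.

### 4.1. The case $\tau\le\tau_1$

Here $\rho_s\le z_0$. For $t\ge0$ define
$$u^t=\big(f_s,\ (g_s)_+-t\,G_+\big),$$
where the subscript $+$ denotes the positive part. This family contains $u_s$.

Since $g_s(z_0)=0$, Lemma 5(ii) gives $f_s(z_0)\ge1$ and $f_s'(z_0)\ge0$. By convexity of $F$, we get $f_s\ge1$ on $[z_0,1]$ and $z_0\ge\rho_+$. Thus $|u^t|\ge1$, and $u^0$ is calibrated by Lemma 9.

We also get $s>1/2$. Indeed, $s\le1/2$ would imply
$$z_0^n<\frac s{n-2+s}\le\frac13<\frac m{2m+1}\le\rho_+^n.$$

Extend $G$ exponentially, as in Section 3. Then $h_{u^t}=h_{u^0}+t^2H$ and $\kappa_{u^t}=\kappa_{u^0}-t^2(s^2+sm)$, where $H=0$ on $(0,z_0)$ and
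$$H=(G'-sG)^2-s^2G^2-sm\,G^2/r\qquad\text{on }(z_0,\infty).$$
On $(z_0,\infty)$ we have $rG'/G\ge s>1/2$, so both $G^2$ and $G^2/r$ increase. Hence $H\ge-(s^2+sm)$ on $(0,1)$ and $H\le-(s^2+sm)$ on $(1,\infty)$. So every $u^t$ is calibrated.

Since $\int_{z_0}^1G'^2r^m\,dr=s$, the value $J(u^t)$ is independent of $t$. It therefore equals $J(u_s)$.

Finally, $G'\ge s$, so the divergence theorem gives, for every $x_0$,
$$\int_{\partial\Omega}G_+(|x-x_0|)\,dS\ge s\big(|\Omega|-z_0^n|\mathbb B|\big).$$
As $0\le(g_s)_+\le1$, Lemma 10 applies on the parameter interval $[0,T]$, where
$$T=\frac{|\partial\Omega|}{s(|\Omega|-z_0^n|\mathbb B|)}.$$
Along the sequences in the statement $T$ is bounded, and $f^t=f_s$ for all $t$. This proves the proposition in this case.

### 4.2. The case $\tau>\tau_1$

Here $g_s(\rho_s)<0$ and $f_s'(\rho_s)<0$, so $z_0<\rho_s<\rho_+$. We construct a path of calibrated core–shell profiles, parametrised by the core radius, on which $J$ is maximal exactly at $u_s$.

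**Step 1: construction.** On $(0,\rho_+]$ define
$$p(\rho)=-\frac{\rho F'(\rho)}{F(\rho)},\qquad A(\rho)=p(\rho)\,\frac{1-\rho^{n-2}}{n-2}.$$
The function $p$ decreases from $m$ to $0$, so $A$ decreases from $m/(n-2)$ to $0$. Define $\rho_-$ by $A(\rho_-)=1/2$.

For $\rho\in(\rho_-,\rho_+)$ define $\alpha_1,\alpha_2\in[0,\pi/2)$ and $\alpha\in(0,\pi/2)$ by
$$\tan^2\alpha_1=\frac{p\,G_+(\rho)}{\rho\,G'(\rho)},\qquad \sin\alpha_2=\frac A{1-A},\qquad \alpha=\max(\alpha_1,\alpha_2).$$
Solve, towards smaller $r$, the problem
$$\ddot\psi+(n-2)\dot\psi=-m\sin\psi\cos\psi,\qquad \psi(\rho)=\alpha,\quad\dot\psi(\rho)=p\cot\alpha .$$
This is equation (2) for $\phi=\pi/2+\psi$.

While $0<\psi<\pi/2$, the function $r^m\psi'$ decreases in $r$. So, going backwards, $\psi$ decreases and reaches $0$ at some $z=z(\rho)>0$, with $v=v(\rho):=\dot\psi(z)>0$. Both $z$ and $v$ are continuous in $\rho$. Define
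$$u^\rho=\begin{cases}\big(\sin\Phi(\tau_1r/z),\ \cos\Phi(\tau_1r/z)\big),&0<r\le z,\\ (\cos\psi,\ -\sin\psi),&z\le r\le\rho,\end{cases}$$
and continue to $[\rho,1]$ as a $C^1$ solution of $L_1f=0$, $L_0g=0$.

Since $\rho f'(\rho)/f(\rho)=-p$, the function $f$ is a positive multiple of $F$ on $[\rho,1]$. Hence $f'(1)=sf(1)$. Also $f'(z\pm)=0$. Thus $u^\rho$ is a core–shell profile, with
$$zg'(z-)=-v_0,\qquad zg'(z+)=-v.$$

The function $\gamma=-g$ is positive and increasing on $(z,1]$. Put $\beta=\gamma(1)$. On $[\rho,1]$ both $r^m\gamma'$ and $r^m(\gamma G'-\gamma'G)$ are constant. This gives
$$1-\beta=\frac{(1-\sin\alpha)\big((1-A)\sin\alpha-A\big)}{\sin\alpha},$$
$$s\beta-\gamma'(1)=\rho^{n-2}\sin\alpha\,\big(\rho G'(\rho)-pG(\rho)\cot^2\alpha\big).$$
By the choice of $\alpha$,
$$\beta\le1\quad\text{and}\quad\gamma'(1)\le s\beta,\qquad\text{with equality in at least one.}\tag{7}$$
More precisely, the first is an equality when $\alpha=\alpha_2$, and the second when $\alpha=\alpha_1$. In particular $|g|\le1$ on $(0,1]$, so $u^\rho$ is calibrated by Lemmas 5 and 9.

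**Step 2: the map $\rho\mapsto z(\rho)$ is injective.** We use an identity of Picone type, as in [BO]. Let $L$ be $L_0$ or $L_1$. Let $y_1,y_2>0$ solve $Ly_i=-V_iy_i$, and put $\ell_i=y_i'/y_i$. Then
$$\big[r^m(y_1^2-y_2^2)(\ell_1-\ell_2)\big]'=r^m\big[(y_1^2+y_2^2)(\ell_1-\ell_2)^2-(V_1-V_2)(y_1^2-y_2^2)\big].$$
Suppose that $\rho_1<\rho_2$ give the same $z$. Apply the identity to $f_1,f_2$ and to $\gamma_1,\gamma_2$, add, and integrate over $(z,1)$.

The boundary terms at $z$ vanish, because $f_i(z)=1$ and each $\gamma_i$ has a simple zero there. The term for $f$ at $r=1$ vanishes, because $\ell_1=\ell_2=s$ there. The term for $\gamma$ at $r=1$ is nonpositive by (7): if, say, $\beta_1<\beta_2$, then $\beta_1<1$, and so $\ell_1(1)=s\ge\ell_2(1)$.

Since $V_iw_i=0$, we obtain
$$0\ge-\int_z^1(V_1-V_2)(w_1-w_2)\,r^m\,dr=\int_z^1(V_1w_2+V_2w_1)\,r^m\,dr.$$
The last integrand is nonnegative, and it is positive on $(\rho_1,\rho_2)$ by Lemma 5(ii). This is a contradiction.

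**Step 3: the two ends of the path.** As $\rho\to\rho_-$, the initial data $(\alpha,p\cot\alpha)$ tend to the equilibrium $(\pi/2,0)$. By continuous dependence, $z\to0$. Since $\gamma$ is increasing and at most $1$, it also follows that $g^\rho\to-1$ locally uniformly on $(0,1]$.

The quantity $\dot\psi^2+m\sin^2\psi$ decreases in $r$, so $v^2\ge m\sin^2\alpha\to m$. Thus $v>v_0$ near $\rho_-$. Moreover, $z(\rho)$ is continuous, injective and tends to $0$ at $\rho_-$, so it is strictly increasing.

As $\rho\to\rho_+$ we have $p\to0$ and $\alpha\to0$. Since $G(\rho_+)>0$, also
$$p\cot\alpha\le p\cot\alpha_1=\sqrt{p\,\rho G'/G}\to0.$$
By monotonicity, $z$ has a positive limit $z_*$. Hence $\psi$ and $\dot\psi$ tend to $0$ uniformly on $[z,\rho]$, and in particular $v\to0$.

So $u^\rho$ converges uniformly on $(0,1]$, with convergence of $J$, to a core–shell profile $u^{\rho_+}$. This profile equals $(1,0)$ on $[z_*,\rho_+]$ and $(F/F(\rho_+),0)$ on $[\rho_+,1]$. It is calibrated by Lemma 9, and $g^{\rho_+}\ge0$.

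**Step 4: $v=v_0$ only at $u_s$.** Suppose that $v(\rho)=v_0$. Then $\pi/2+\psi(r)=\Phi(\tau_1r/z)$. Since $\psi'>0$ on $[z,\rho]$, we have $u^\rho(r)=U_{\tilde\tau}(\tilde Rr)$, where $\tilde R=\tau_1/z$ and $\tilde\tau=\rho\tilde R<\tau_2$.

The function $r^m\gamma'$ is nonincreasing on $[z,1]$. Together with (4), this gives
$$\beta\le vz^{m-1}\int_z^1r^{-m}\,dr<\frac{v_0}{n-2}<1 .$$
By (7), $\gamma'(1)=s\beta$. The uniqueness in Lemma 6 now gives $u^\rho=u_s$ and $\rho=\rho_s$.

By Step 3, $v-v_0$ does change sign. Therefore $\rho_s\in(\rho_-,\rho_+)$, $u^{\rho_s}=u_s$, and
$$v>v_0\ \text{ on }(\rho_-,\rho_s),\qquad v<v_0\ \text{ on }(\rho_s,\rho_+).$$

**Step 5: the maximum of $J$.** The function $\alpha_2$ is positive and analytic, and $\alpha_1$ is analytic where it is positive. So, outside a discrete set of parameters, $\alpha$ coincides locally with $\alpha_1$ or with $\alpha_2$. At such parameters Lemma 5(iii) gives
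$$\frac{d}{d\rho}J(u^\rho)=z^{n-3}(v^2-v_0^2)\frac{dz}{d\rho}+2\big(\gamma'(1)-s\beta\big)\frac{d\beta}{d\rho}.$$
The last term vanishes, because locally either $\gamma'(1)\equiv s\beta$ or $\beta\equiv1$. Hence the continuous function $J(u^\rho)$ increases strictly on $(\rho_-,\rho_s]$ and decreases strictly on $[\rho_s,\rho_+]$. In particular, $J(u^\rho)\le J(u_s)$.

**Step 6: conclusion.** We have $g^\rho\le1$ everywhere, and $g^\rho(r)\le g^\rho(1)$ for $r>1$. Also $\sup_{x_0}|\partial\Omega\cap B_\varepsilon(x_0)|\to0$ as $\varepsilon\to0$. So by Step 3 there is $\rho'$ near $\rho_-$ with
$$\int_{\partial\Omega}g^{\rho'}(|x-x_0|)\,dS<0\qquad\text{for all }x_0.$$
Lemma 10, applied to the path from $u^{\rho_+}$ to $u^{\rho'}$, gives the required profile.

The constants $\kappa_{u^\rho}$ are bounded, since $|g(1)|\le1$ and $f(1)\le f(\rho)/\rho\le1/\rho_-$. If $J(u^{\rho_j})\to J(u_s)$, then $\rho_j\to\rho_s$ by Step 5, and so $f^{\rho_j}\to f_s$ in $C^1_{\rm loc}(0,1]$. Proposition 11 is proved. ∎

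## 5. Proof of Theorem 1

The assertion about $P$ is contained in Lemma 7.

### The inequality (a)

Suppose that $\sigma_1(\Omega)\ge s$, and take $u$ from Proposition 11. Every component of $\mathbf u$ has zero boundary mean, so $Q_\Omega(\mathbf u)\ge0$. Also
$$\omega J(u)\le\omega J(u_s)=\omega sP(s)=s|\partial\Omega|.$$
Inequality (6) therefore forces $|\Omega\setminus\mathbb B|=0$. As $\Omega$ is Lipschitz and $|\Omega|=|\mathbb B|$, we get $\Omega=\mathbb B$. This contradicts $P(s)>1$. ∎

### Maximising sequences (c)

After dilations by factors tending to $1$, we may assume that $\sigma_1(\Omega_j)=s$. Take translations and profiles $u_j$ from Proposition 11, and write $Q_j=Q_{\Omega_j}$.

Since $Q_j(\mathbf u_j)\ge0$, inequality (6) gives $J(u_j)\to J(u_s)$, and hence $f_j\to f_s$. It then also gives
$$Q_j(\mathbf u_j)\to0,\qquad\int_{\Omega_j\setminus\mathbb B}\chi\to0 .$$
As $\chi$ is positive and increasing on $(1,\infty)$, we get $|\Omega_j\setminus\mathbb B|\to0$. Hence $|\Omega_j\triangle\mathbb B|\to0$.

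Let $\eta\in C_c^\infty(\mathbb R^n\setminus\{0\})$, and put $\mathbf f_j=f_j\,x/r$ and $\varphi_j=\eta\,x/(rf_j)$. The form $Q_j$ is nonnegative on maps with zero boundary mean. Subtracting a constant from $\varphi_j$ does not change the bilinear expression $Q_j(\mathbf f_j,\varphi_j)$. So Cauchy–Schwarz gives
$$|Q_j(\mathbf f_j,\varphi_j)|\le Q_j(\mathbf u_j)^{1/2}\,\|\nabla\varphi_j\|_{L^2(\mathbb R^n)}\to0 .$$
Since $\mathbf f_j\cdot\varphi_j=\eta$, it follows that
$$s\int_{\partial\Omega_j}\eta\ \longrightarrow\ \int_{\mathbb B}\nabla\Big(f_s\frac xr\Big)\cdot\nabla\Big(\frac{\eta\,x}{rf_s}\Big)=\int_{\mathbb B}V_s\eta+s\int_{\partial\mathbb B}\eta=s\int\eta\,d\mu_s .$$
The total masses converge to that of $\mu_s$, and $\mu_s(\{0\})=0$. Therefore $dS|_{\partial\Omega_j}\to\mu_s$ weakly. ∎

### Sharpness (b)

For $0\le q\le C/r^2$ on $\mathbb B$, let $0=\lambda_0(q)\le\lambda_1(q)\le\cdots$ be the min–max values on $H^1(\mathbb B)$ of
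$$\int_{\mathbb B}|\nabla\varphi|^2\Big/\Big(\int_{\partial\mathbb B}\varphi^2+\int_{\mathbb B}q\varphi^2\Big).$$
They are nonincreasing in $q$.

**Lemma 12.** $\lambda_1(V_s/s)\ge s$.

*Proof.* It suffices to show that the form
$$E(\varphi)=\int_{\mathbb B}(|\nabla\varphi|^2-V_s\varphi^2)-s\int_{\partial\mathbb B}\varphi^2$$
is nonnegative on a closed subspace of codimension one. By Hardy's inequality $E$ is continuous on $H^1(\mathbb B)$. So it is enough to consider smooth $\varphi$ that vanish near $0$.

Write $\varphi=\varphi_0(r)+\varphi_1$, where $\varphi_1$ has mean zero on every sphere centred at $0$. Then $E(\varphi)=E(\varphi_0)+E(\varphi_1)$.

Let $i\in\{0,1\}$, and let $y\not\equiv0$ be a $C^1$ solution of $L_iy=-V_sy$ with $y'(1)=sy(1)$. If $\zeta$ vanishes near $0$ and at the zeros of $y$, integration by parts gives
$$\int_0^1\Big(\zeta'^2+\Big(\frac{im}{r^2}-V_s\Big)\zeta^2\Big)r^m\,dr-s\zeta(1)^2=\int_0^1\Big(\zeta'-\frac{y'}y\zeta\Big)^2r^m\,dr\ge0.\tag{8}$$
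The first nonzero Laplace eigenvalue of $\mathbb S^{n-1}$ is $m$. So (8) with $y=f_s$, applied on each ray, gives $E(\varphi_1)\ge0$.

If $n\le6$, then $g_s$ is strictly decreasing and has exactly one zero $z$. By (8), $E(\varphi_0)\ge0$ whenever $\varphi_0(z)=0$.

If $n\ge7$, then $V_s\le m/r^2\le(n-2)^2/(4r^2)$. By Hardy's inequality, $E(\varphi_0)\ge0$ whenever $\varphi_0(1)=0$. ∎

**Lemma 13.** *Let $q\ge0$ be bounded, with compact support in $\mathbb B$, and let $\theta_\varepsilon\to1$. In each cube $K$ of the grid $\varepsilon\mathbb Z^n$ with $\int_Kq>0$, remove from $\mathbb B$ the concentric closed ball $H_K$ with $|\partial H_K|=\theta_\varepsilon\int_Kq$. For small $\varepsilon$ this gives a smooth domain $\Omega_\varepsilon$, and*
$$|\Omega_\varepsilon|\to|\mathbb B|,\qquad|\partial\Omega_\varepsilon|=\omega+\theta_\varepsilon\int q,\qquad\liminf_{\varepsilon\to0}\sigma_k(\Omega_\varepsilon)\ge\lambda_k(q).$$

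*Proof.* The radii $r_K$ of the holes are $O(\varepsilon^{n/m})=o(\varepsilon)$. So the doubled ball $2H_K$ lies in $K$, and the first two claims follow.

Suppose that $\int_{\Omega_\varepsilon}|\nabla\varphi_\varepsilon|^2+\int_{\partial\Omega_\varepsilon}\varphi_\varepsilon^2$ is bounded. Extend $\varphi_\varepsilon$ harmonically into the holes. By scaling,
$$\int_{H_K}|\nabla\varphi_\varepsilon|^2\le C\int_{2H_K\setminus H_K}|\nabla\varphi_\varepsilon|^2.$$
So $\varphi_\varepsilon$ is bounded in $H^1(\mathbb B)$. Along a subsequence it converges to some $\varphi$, weakly in $H^1(\mathbb B)$ and strongly in $L^2(\mathbb B)$ and $L^2(\partial\mathbb B)$. The total volume of the holes tends to zero, so $\mathbf 1_{\Omega_\varepsilon}\nabla\varphi_\varepsilon\rightharpoonup\nabla\varphi$. Thus
$$\int_{\mathbb B}|\nabla\varphi|^2\le\liminf\int_{\Omega_\varepsilon}|\nabla\varphi_\varepsilon|^2.$$

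Let $c_K$ be the mean of $\varphi_\varepsilon$ on $K$. The scaled trace inequality, Hölder's inequality and the Sobolev–Poincaré inequality on $K$ give
$$\int_{\partial H_K}(\varphi_\varepsilon-c_K)^2\le Cr_K\int_{H_K}|\nabla\varphi_\varepsilon|^2+\frac C{r_K}\int_{H_K}(\varphi_\varepsilon-c_K)^2\le Cr_K\int_K|\nabla\varphi_\varepsilon|^2 .$$
The sum of these terms over $K$ tends to $0$. Also $\sum_Kc_K^2|\partial H_K|\to\int q\varphi^2$, by the Poincaré inequality on the cubes. Hence
$$\int_{\partial\Omega_\varepsilon}\varphi_\varepsilon^2\to\int_{\partial\mathbb B}\varphi^2+\int_{\mathbb B}q\varphi^2.$$

We may assume that $\liminf\sigma_k(\Omega_\varepsilon)$ is finite, and pass to a subsequence realising it. Apply the above to the first $k+1$ orthonormal eigenfunctions and their linear combinations. Their limits span a $(k+1)$-dimensional space on which the Rayleigh quotient is at most $\liminf\sigma_k(\Omega_\varepsilon)$. ∎

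To prove (b), fix $s'<s$. Since $P(s')>P(s)$, there is a bounded $q$ with
$$0\le q\le V_{s'}/s',\qquad\int q=\omega(P(s)-1).$$
By the intermediate value theorem we can choose $\theta_\varepsilon\to1$ so that $\Omega_\varepsilon$, dilated to volume $|\mathbb B|$, has perimeter exactly $\omega P(s)$. Lemmas 12 and 13 give $\liminf\sigma_1\ge s'$ for these domains. Letting $s'\uparrow s$ and using (a) proves (b). ∎

## 6. Proofs of the corollaries

Normalise $|\Omega|=|\mathbb B|$. By the isoperimetric inequality, either $\Omega$ is a ball, with $\sigma_1=1$, or $|\partial\Omega|=\omega P(s)$ for a unique $s\in(0,1)$.

*Corollary 2.* In the second case, Theorem 1 gives the sharp strict bound $\sigma_1^m|\partial\Omega|<\omega s^mP(s)$. By Lemma 7, the function $s^mP(s)=s^m+s^{m-1}M(s)$ tends to $0$ at $s=0$, tends to $1$ at $s=1$, and exceeds $1$ for $s$ near $1$. So its maximum is interior and greater than the value for the ball. This gives the formula and the non-attainment. Along a maximising sequence, the parameters $s_j$ subconverge to a maximiser, and Theorem 1(c) applies. ∎

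*Corollary 3.* Similarly, Theorem 1 gives the sharp strict bound $\sigma_1|\partial\Omega|<\omega(s+M(s))$. By Lemma 7, $s+M(s)$ decreases strictly from $\frac m{n-2}\sin^2\Phi_{\max}$ to $1$. Since $\omega=n|\mathbb B|$, the result follows. ∎

## 7. Proof of Theorem 4

**Lower bound.** Let $j\ge1$. Suppose that $\varphi$ is orthogonal in $L^2(\partial\mathbb B)$ to the first $j$ Steklov eigenfunctions of $\mathbb B$, and in $L^2(\mathbb B)$ to the first $j$ Neumann eigenfunctions. The two Weyl laws give
$$\int_{\partial\mathbb B}\varphi^2+t\int_{\mathbb B}\varphi^2\le C\big(j^{-1/m}+tj^{-2/n}\big)\int_{\mathbb B}|\nabla\varphi|^2 .$$
Take $t=j^{2/n-1/m}$ and $q=t\,\mathbf 1_{\{r<1/2\}}$. Then $\lambda_{2j}(q)\ge cj^{1/m}$. By Lemma 13 there is a smooth domain with
$$\sigma_{2j}^m\,|\partial\Omega|\ge c\,j^{1+2/n-1/m}=c\,j^{(n^2-2)/(nm)}.$$
This proves the lower bound for $k\ge2$. For $k=1$ use the ball.

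**Upper bound.** We claim that
$$\sigma_k(\Omega)\,|\Omega|^{1/n}\le C_nk^{1/m}.\tag{9}$$
Multiplying (1) by the $(n-2)$-th power of (9) gives $\sigma_k^m|\partial\Omega|\le Ck^{(n^2-2)/(nm)}$, as required.

To prove (9), tile $\mathbb R^n$ by unit cubes $K$, and write $3K$ and $5K$ for the concentric dilates. The relative isoperimetric inequality gives a constant $C_0=C_0(n)$ with
$$\min(|\Omega\cap3K|,\ |3K\setminus\Omega|)\le C_0\,|\partial\Omega\cap3K|.$$
Put $\delta=1/(4\cdot5^nC_0)$, and scale $\Omega$ so that $\sigma_k(\Omega)=2/\delta$.

Call $K$ *good* if $|\partial\Omega\cap3K|>\delta|\Omega\cap5K|$. For a good cube, a $1$-Lipschitz cutoff equal to $1$ on $3K$ and supported in $5K$ has Rayleigh quotient less than $1/\delta$. There cannot be $k+1$ such functions with essentially disjoint supports. Sorting the cubes by their coordinates modulo $5$, we see that the number $N$ of good cubes is at most $5^nk$.

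If $K$ is not good, then
$$\min(|\Omega\cap3K|,\ |3K\setminus\Omega|)\le C_0\delta\,|\Omega\cap5K|\le\tfrac14.\tag{10}$$
Call $K$ *heavy* if $|\Omega\cap K|\ge1/2$. By (10), a heavy cube adjacent to a non-heavy cube is good. So every coordinate line of cubes that contains a heavy cube also contains a good one. By the Loomis–Whitney inequality, there are at most $N^{n/m}$ heavy cubes.

If $K$ is neither good nor heavy, then (10) gives $|\Omega\cap K|\le C_0\delta|\Omega\cap5K|$. Summing, these cubes contain at most a quarter of the volume of $\Omega$. Thus
$$\tfrac34|\Omega|\le N+N^{n/m}\le Ck^{n/m},$$
which is (9). ∎
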